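# The Monadic Theory of $\omega_n$ May Be Decidable

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** For every natural number $n$ we construct a forcing extension of $L$ in which the monadic second-order theories of $\omega_1,\dots,\omega_n$, and of the class of all ordinals below $\omega_{n+1}$, are decidable. No large cardinals are used. It follows that for every $n\ge2$ the decidability of the monadic theory of $\omega_n$ is independent of ZFC.

## 0. Introduction

The monadic theory of an ordinal $\alpha$ is the set of sentences true in $(\alpha,<)$ in the language that quantifies over elements and over arbitrary subsets. We ask how far up the ordinals this theory can be decidable.

Büchi proved decidability for $\omega$, for $\omega_1$, and for the class of ordinals below $\omega_2$ ([Bü]; see also [Sh] and the survey [Gu]). From $\omega_2$ on, the language can speak about reflection of stationary sets, and the theory depends on the universe. Gurevich, Magidor and Shelah [GMS] showed, starting from a weakly compact cardinal, that the theory of $\omega_2$ can have any prescribed Turing degree. In particular it can be decidable. Lifsches and Shelah [LiSh1] obtained undecidability without the large cardinal.

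In [LiSh2] and [LiSh3] the same authors add generic semi-clubs to all uncountable regular cardinals, in order to limit what can be interpreted in a chain. Such limitations do not give decidability, as the real line shows ([GuSh]). The stronger question is whether the monadic theory of well orders can be decidable (cf. [Sh1, §2]). To our knowledge no model with a decidable theory of $\omega_3$ was known, under any hypothesis. Nor was a model with a decidable theory of $\omega_2$ known from the consistency of ZFC alone. We prove:

**Theorem.** *For every $n\ge1$ there is a cofinality preserving forcing extension of $L$ in which, for all $j\le n$, the monadic theory of $\omega_j$ and the monadic theory of the class of ordinals below $\omega_{j+1}$ are decidable.*

With [LiSh1], this shows that for each $n\ge 2$ the decidability of the theory of $\omega_n$ is independent of ZFC. One algorithm serves for all $n$, but the model depends on $n$. We do not settle the problem for $\aleph_\omega$ or for the class of all ordinals.

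The known decidable theory of $\omega_2$ comes from Magidor's model [Ma]. There every stationary set of points of cofinality $\omega$ reflects at almost every point of cofinality $\omega_1$. In $\omega_3$ this is impossible: there are $\aleph_2$ disjoint stationary sets of such points, and at most $\aleph_1$ of them reflect at a given point of cofinality $\omega_1$ (see [JeSh]). We go in the opposite direction and make the patterns of reflection as unconstrained as we can.

Call a set $U$ of points of cofinality $\omega_k$ *predictable* if some single set contains a club below each point of $U$ and is nonstationary below every other point of that cofinality. In §1 we reduce the monadic theory to a theory of stationary sets. In §2 we force a uniformization principle that makes all sets of points of cofinality $\omega_k$ predictable. We apply this forcing for $k=n,n-1,\dots,1$, in this order, and finish by adding Cohen reals.

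Each step adds unpredictable sets at the cofinalities already treated, and §§3 and 4 describe these sets. Predictability turns out to be a local property, and every set is dense in a well-behaved *hull*. In §5 we eliminate quantifiers over the well-behaved sets, by gluing local witnesses along semi-clubs. In §6 we pass to arbitrary sets through their hulls.

Beyond textbook set theory, the proof of the theorem uses only Jensen's squares in $L$ and the facts on partial theories quoted in 1.4.

## 1. Partial Theories and Stationary Sets

This section is in ZFC. The reduction is a version of [Sh, §4]. We prove it in the form we need.

**Notation 1.1.** Fix $n\ge1$ and let $\Omega=\omega_n+1$. The *level* of $\alpha\in\Omega$ is $k\ge 1$ if $\operatorname{cf}\alpha=\omega_k$, and is $0$ if $\operatorname{cf}\alpha\le\omega$. The set of points of level $k$ is $S_k$, and $S_{<k}$, $S_{\le k}$ have the obvious meaning.

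Let $\delta$ have positive level. "Almost all $\alpha<\delta$" means all $\alpha$ in some club of $\delta$. A set $X$ is *null* or *stationary at* $\delta$ according as $X\cap\delta$ is nonstationary or stationary in $\delta$. For sets or functions, $X=_\delta Y$ means that they agree at almost all $\alpha<\delta$. Note that $S_k$ is stationary at $\delta$ exactly when $k$ is below the level of $\delta$. Passing to the limit points of a club gives:

$(*)$ If a property holds for almost all $\alpha<\delta$, then for almost all $y<\delta$ of positive level it holds for almost all $\alpha<y$.

We view an $r$-tuple of sets as a function into $2^r$. Conversely, a function with finite range is coded by the tuple of its fibres.

**Definition 1.2.** We define a language $\mathcal L_j$, and for $\delta\in S_j$ an $\mathcal L_j$-structure on the algebra of subsets of $\delta$ modulo null sets, by induction on $j\ge1$. The language is the first-order language of Boolean algebras together with:

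(i) constants $S_0,\dots,S_{j-1}$;

(ii) a unary predicate $\mathrm{Reg}$, which is interpreted in 4.1 and is not used before that;

(iii) for $1\le i<j$ and every $\mathcal L_i$-formula $\varphi(\bar X)$, a function symbol $[\varphi]_i$.

For $\bar X\subseteq\Omega$ we write $\delta\models\varphi(\bar X)$ if the classes of $\bar X\cap\delta$ satisfy $\varphi$. The symbols in (iii) are interpreted by
$$[\varphi]_i(\bar X)=\{y\in S_i: y\models\varphi(\bar X)\}.$$
Every term $t$ thus has a value $t(\bar X)\subseteq\Omega$. By $(*)$, $\bar X=_\delta\bar Y$ implies $t(\bar X)=_\delta t(\bar Y)$, so the structures are well defined. A *basic* formula is a Boolean combination of equations $t=0$.

**Definition 1.3.** Let $C$ be a nonempty well order and $\bar A$ an $l$-tuple of subsets. As in [LiSh3], $\mathrm{Th}^0(C;\bar A)$ records the inclusions between these sets, which of them are empty or singletons, and the order of the singletons. Further,
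$$\mathrm{Th}^{m+1}(C;\bar A)=\{\mathrm{Th}^m(C;\bar A,B):B\subseteq C\}.$$
These $(m,l)$-*theories* lie in a finite computable set $T_{m,l}$. The truth of a monadic formula can be read off effectively from $\mathrm{Th}^m$, for an $m$ computed from the formula.

**Theorem 1.4** ([Sh, 2.4 and 4.1], with the decidability of the theory of $\omega$).

*(1) The $(m,l)$-theory of a well-ordered sum is determined by the sequence of theories of the summands. So sums of theories are defined.*

*(2) There are computable operations on $T_{m,l}$ which on theories give $s+t$ and $s\cdot\omega=s+s+\cdots$.*

*(3) If $\operatorname{cf}\gamma>\omega$ and $\bar A\subseteq\gamma$, there is a club $J\subseteq\gamma$ such that for each $\alpha<\gamma$ the theory $\mathrm{Th}^m([\alpha,\beta);\bar A)$ is the same for all $\beta>\alpha$ in $J$ of cofinality $\omega$.*

**Definition 1.5.** A club $C\subseteq\delta$ is *tidy* if the successor in $C$ of each of its points is in $S_0$. A sequence $s=\langle s_\alpha:\alpha<\delta\rangle$ of $(m,l)$-theories is *homogeneous on* a tidy club $C$ if
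$$\sum_{\gamma\in C\cap[\alpha,\beta)}s_\gamma=s_\alpha\qquad\text{whenever }\alpha<\beta\text{ are in }C\text{ and }\beta\in S_0 .$$

Every club has a tidy subclub starting at any prescribed point of it. Homogeneity passes to tidy subclubs, and the sums over corresponding intervals are unchanged.

**Lemma 1.6.** *From $j,m,l$ and $a,t\in T_{m,l}$ one can compute $\mathcal L_j$-formulas $\mathrm{hom}$ and $\mathrm{sum}_{a,t}$ such that for $\delta\in S_j$ and every $\delta$-sequence $s$ of $(m,l)$-theories:*

*(a) $\delta\models\mathrm{hom}(s)$ iff $s$ is homogeneous on some tidy club;*

*(b) if $s$ is homogeneous on $C$ and $s_{\min C}=a$, then $\delta\models\mathrm{sum}_{a,t}(s)$ iff $\sum_{\gamma\in C}s_\gamma=t$.*

**Proof.** We use induction on $j$, and for fixed $j$ on $m$. Call a value of $s$ *frequent* if it is taken on a stationary set, and *low* if it is taken on a stationary subset of $S_0$. Let $\mathrm{hom}(s)$ say:

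(i) $a+b=a$ and $b\cdot\omega=b$ whenever $a$ is frequent and $b$ is low;

(ii) for almost all $y$ of positive level, if $a$ is frequent and $y\models\mathrm{sum}_{a,t}(s)$, then $t+s_y=a$.

Suppose $s$ is homogeneous on $C$. Summing from a point with value $a$ to the successor in $C$ of a later point gives $a+b=a$ and (ii). Summing along $\omega$ points of $C\cap S_0$ with value $b$ gives $b\cdot\omega=b$.

Conversely, assume (i) and (ii). Take a tidy club $C$ on which all values are frequent, all values on $S_0$ are low, and (ii) has no exceptions. We prove the equation of 1.5 by induction on $\beta$. Let $\beta$ be the successor in $C$ of $\gamma$. The case $\gamma=\alpha$ is trivial. Otherwise use (i) if $\gamma\in S_0$, and use (ii), together with (b) for $C\cap[\alpha,\gamma)$, if $\gamma\notin S_0$. If $\beta$ is a limit point of $C$, cut the interval at a cofinal $\omega$-sequence of points of $C\cap S_0$ with a common value $b$. The sum is then $s_\alpha+b\cdot\omega=s_\alpha$.

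We turn to (b). For $m=0$ the sum is $a$, since $\mathrm{Th}^0$ of the whole chain equals $\mathrm{Th}^0$ of every sufficiently long initial segment.

Let $s$ consist of $(m+1,l)$-theories. We claim that $\sum_Cs_\gamma$ is the set of all $a'+t'$ for which $a'\in a$ and there are $s'$ and $b$ such that
$$s'_\alpha\in s_\alpha\text{ for almost all }\alpha,\qquad b\text{ is a low value of }s',\qquad \delta\models\mathrm{hom}(s')\wedge\mathrm{sum}_{b,t'}(s').$$
This description is expressible in $\mathcal L_j$.

A member of $\sum_Cs_\gamma$ has the form $\sum_Cu_\gamma$ with $u_\gamma\in s_\gamma$. By 1.4(3) there is a tidy club $C'$ of limit points of $C$ such that the sums $s'_\alpha$ of $u$ between consecutive points of $C'$ form a homogeneous sequence. Homogeneity of $s$ gives $s'_\alpha\in s_\alpha$. We may start $C'$ at a point of $S_0$ where $s'$ has a low value $b$. The sum $a'$ of $u$ below that point belongs to $a$, as required.

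Conversely, given $a',s',b$, take a tidy club $C'\subseteq C$ on which $s'$ is homogeneous and $s'_\alpha\in s_\alpha$. Let it start above $\min C$, at a point of $S_0$ with $s'$-value $b$. It cuts a chain realizing $\sum_Cs_\gamma$ into blocks with theories $a$ and $s_\alpha$ $(\alpha\in C')$. Expand these blocks to have theories $a'$ and $s'_\alpha$. The expanded chain has theory $a'+t'$. ♡

**Conclusion 1.7.** *Suppose that the $\mathcal L_i$-theory of $\omega_i$ is decidable for $1\le i\le j$. Then the monadic theories of $\omega_j$ and of the class of ordinals below $\omega_{j+1}$ are decidable.*

**Proof.** Fix $m$. Call an $(m,0)$-theory $a$ *$i$-stable* if the constant $\omega_i$-sequence $a$ is homogeneous on a tidy club. By 1.6 this is decidable, and if it holds then $a\cdot\omega_i$ is computable. Let $\Theta_j$ be the closure of $\{\mathrm{Th}^m(1)\}$ under $+$, under $a\mapsto a\cdot\omega$, and under $a\mapsto a\cdot\omega_i$ for $i$-stable $a$ and $1\le i\le j$. This is a computable set of theories of ordinals below $\omega_{j+1}$.

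By induction it contains $\mathrm{Th}^m(\alpha)$ for every nonzero $\alpha<\omega_{j+1}$. We may assume that $\alpha>1$ is additively indecomposable. If $\operatorname{cf}\alpha=\omega$, Ramsey's theorem gives $\mathrm{Th}^m(\alpha)=a+b\cdot\omega$ with $a,b$ theories of smaller ordinals.

If $\operatorname{cf}\alpha=\omega_i$ with $i\ge1$, take $J$ as in 1.4(3). Choose a continuous cofinal sequence $\langle\beta_\xi:\xi<\omega_i\rangle$ of indecomposable members of $J$, whose first and successor terms have cofinality $\omega$. For $\xi<\eta\in S_0$ the interval $[\beta_\xi,\beta_\eta)$ is isomorphic to $[0,\beta_\eta)$. So all these intervals have one theory $a$. This $a$ is $i$-stable, and $\mathrm{Th}^m(\alpha)=a\cdot\omega_i$.

This decides the theory of the class. The case $\alpha=\omega_j$ shows that $\Theta_{j-1}$ has a $j$-stable member. For any such member $a$ we have $\mathrm{Th}^m(\omega_j)=a\cdot\omega_j$. ♡

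## 2. The Forcing

**Definition 2.1.** Let $1\le k\le n$.

(1) A function $g$ on $S_{\le k}$ is *continuous* if for every $\delta\in S_{\le k}$ of positive level, $g(\alpha)=g(\delta)$ for almost all $\alpha<\delta$. Adapting a term of [LiSh2], we call $T\subseteq S_{\le k}$ a *$k$-semi-club* if its characteristic function is continuous.

(2) A *$k$-problem* assigns to each $\alpha\in S_{\le k}$ an interval $B(\alpha)$ of $\omega_k$, so that:

(i) $\bigcap_{\alpha\in d}B(\alpha)\ne\emptyset$ whenever $d\subseteq S_{<k}$ and $|d|<\omega_k$;

(ii) for $\delta\in S_k$, $B(\delta)$ is a singleton, and $B(\delta)\subseteq B(\alpha)$ for almost all $\alpha<\delta$.

(3) A *solution* is a continuous $g$ with $g(\alpha)\in B(\alpha)$ for all $\alpha\in S_{\le k}$. The principle $\mathrm U_k$ says that every $k$-problem has a solution.

In particular, $\mathrm U_k$ uniformizes constant colourings on clubs. For the points of cofinality $\omega_1$ in $\omega_2$ this is known to be consistent with CH (see [AsTa]), although uniformization of arbitrary colourings is not [Sh2]. As is usual for such iterations (cf. [StKi]), we use conditions whose coordinates are objects of the ground model. Our iteration need not be closed. We prove distributivity by restricting it to a model in which limits of uncountable cofinality can be controlled.

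**Theorem 2.2.** *Let $\kappa=\omega_k$, where $1\le k\le n$. Assume $\kappa^{<\kappa}=\kappa$ and $2^{\omega_n}=\omega_{n+1}$. There is a $\kappa^+$-c.c. forcing which adds no sequences of ordinals of length $<\kappa$ and which forces $\mathrm U_k$ and $2^{\omega_n}=\omega_{n+1}$.*

**Proof.** For $\delta\in S_k$ fix a club $e_\delta\subseteq\delta\cap S_{<k}$ of order type $\kappa$. Each problem will come with clubs $C_\delta\subseteq e_\delta$ witnessing (ii). Put $B(\alpha)=\kappa$ at points of level $>k$.

**STEP 1: The iteration.** An *approximation* is a pair $(g,c)$ such that:

(a) $g:d\to\kappa$, where $d\subseteq\Omega$, $|d|<\kappa$, and $d$ contains its limit points of uncountable cofinality;

(b) if $x\in d$ has level strictly between $0$ and $k$, then almost all $\alpha<x$ are in $d$ and satisfy $g(\alpha)=g(x)$;

(c) $c$ is a function on $d\cap S_k$, and $c(\delta)$ is a closed, possibly empty, subset of $e_\delta\cap d$ on which $g$ has the value $g(\delta)$.

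An extension enlarges $g$ and end-extends each $c(\delta)$. The approximation *respects* $(B,\bar C)$ if $g(\alpha)\in B(\alpha)$ and $c(\delta)\subseteq C_\delta$ throughout.

Define $P_\beta$ for $\beta\le\omega_{n+1}$ by induction, together with $P_\beta$-names $(B_\beta,\bar C_\beta)$ for problems. A condition in $P_\beta$ is a function $p$ from a subset of $\beta$ of size $<\kappa$ to approximations of the ground model. We require, for each $\gamma\in\operatorname{dom}p$, that $p\restriction\gamma$ is a condition forcing that $p(\gamma)$ respects $(B_\gamma,\bar C_\gamma)$. Extension is coordinatewise.

If $r\in P_\gamma$ extends $p\restriction\gamma$, then $r\cup p\restriction[\gamma,\beta)$ is a condition. So $P_\gamma$ is a complete suborder of $P_\beta$. The following steps show inductively that each $P_\beta$ preserves cofinalities, so the levels do not change.

**STEP 2: The chain condition.** Suppose that in each coordinate the functions $g$ of $p$ and $p'$ agree on their common domain, and that at common points $\delta$ one of the two sets $c(\delta)$ end-extends the other. By induction on the coordinates, the coordinatewise union $p\cup p'$ is then a common extension. In particular, the union of two compatible conditions is a condition.

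Given $\kappa^+$ conditions, form a $\Delta$-system from their sets of pairs (coordinate, point of the domain). There are at most $\kappa^{<\kappa}=\kappa$ possibilities for the values of $g$ and $c$ on the root. Hence two of the conditions are compatible.

**STEP 3: A model.** Let $M=\bigcup_{r<\omega}M_r$, where the $M_r$ are elementary submodels of a large $H(\chi)$, of size $\kappa$, with $\kappa\subseteq M_r\in M_{r+1}$. We put the iteration and the sequence of the $e_\delta$ in $M_0$. We may also put in any $\kappa$ prescribed objects. Let $D=M\cap\Omega$.

*$D$ contains its limit points of uncountable cofinality.* Indeed, such a point is a limit point of some $M_r\cap\Omega$. The closure of that set belongs to $M_{r+1}$ and has size $\kappa$, so it is a subset of $M_{r+1}$.

*For $x\in D\setminus S_k$, the set $D\cap x$ has a cofinal subset of size $<\kappa$.* If $\operatorname{cf}x<\kappa$ this follows by elementarity, and for limit $x$ the subset may be taken to be a club of $x$. If $\operatorname{cf}x>\kappa$, use the ordinals $\sup(M_r\cap x)$ for large $r$.

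For $\beta\in M$ let $P^M_\beta$ consist of the conditions whose coordinates lie in $M$ and whose domains are subsets of $D$. These conditions need not belong to $M$.

*If $I\in M$ is dense and open in $P_\beta$, then $I\cap P^M_\beta$ is dense in $P^M_\beta$.* To see this, take in $M$ a maximal antichain inside $I$. By Step 2 it is a subset of $M$, hence of $P^M_\beta$. Any $p\in P^M_\beta$ is compatible with some member $p'$ of it, and $p\cup p'\in I\cap P^M_\beta$.

**STEP 4: Limits.** Consider a sequence of fewer than $\kappa$ approximations with domains in $D$, each extending the earlier ones. Let $d$, $g$, $c(\delta)$ be the unions. The sequence is *fair* if:

(f1) $\omega_n\in d$;

(f2) for $x\in d\setminus S_k$, the set $d\cap x$ is cofinal in $D\cap x$;

(f3) for $\delta\in d\cap S_k$, the set $c(\delta)$ is cofinal in $d\cap\delta$.

An approximation is *good* if it satisfies (f1)–(f3) itself. A sequence of good approximations is fair.

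We define the *limit* of a fair sequence. Whenever $c(\delta)$ is nonempty and has no maximum, add $x_\delta=\sup c(\delta)$ to $d$ and to $c(\delta)$, with value $g(\delta)$. We have $x_\delta\in e_\delta\subseteq D$. By (f3), $x_\delta\notin d$ and $\delta$ is the first point of $d$ above $x_\delta$. So no point receives two values.

The limit is an approximation. Clause (c) is clear, and clause (b) at $x_\delta$ is witnessed by $c(\delta)$. For (a), let $x\notin d$ be a limit point of the new domain, of uncountable cofinality. It is a limit point of $d$, so $x\in D$. By (f1) there is a first point $\delta$ of $d$ above $x$. By (f2) we have $\delta\in S_k$, and by (f3) $x=x_\delta$.

The limit is good. It respects any $(B,\bar C)$ that all terms respect, because $x_\delta\in C_\delta$ and hence $g(\delta)\in B(x_\delta)$.

Call $p\in P^M_\beta$ good if all its coordinates are good. A chain of fewer than $\kappa$ successively stronger good conditions then has a good common extension, its coordinatewise limit.

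**STEP 5: Distributivity.** We show by induction on $\beta\in M$ that the good conditions are dense in $P^M_\beta$. By Steps 3 and 4 this gives:

$(\dagger)_\beta$ Every condition in $P^M_\beta$ has a good extension lying in any fewer than $\kappa$ prescribed dense open sets from $M$.

Let $p\in P^M_\beta$. Suppose first that $\beta=\gamma+1$. We extend $p\restriction\gamma$ through good conditions using $(\dagger)_\gamma$. Meanwhile we extend $p(\gamma)$, taken to be empty if undefined, by alternating the following two operations $\omega$ times.

(A) Let $d$ be the current domain. Choose $d'\subseteq D$ of size $<\kappa$ which includes $d$, satisfies (f1) and (f2), contains its limit points of uncountable cofinality, and includes a club of each of its points of level strictly between $0$ and $k$. By Step 3 such a set is obtained by closing off in $\omega$ steps. Decide $B_\gamma(\alpha)$ for all $\alpha\in d'$. By 2.1(i) we can give all new points outside $S_k$ one common permitted value. Give each new $\delta\in S_k$ its permitted value, and put $c(\delta)=\emptyset$. Clause (b) holds at a new point of positive level because $d$ is bounded below it.

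(B) For each $\delta\in d'\cap S_k$ choose a bound for $d'\cap\delta$ in $e_\delta$. Decide the first point of $C_{\gamma,\delta}$ of cofinality $\omega$ above this bound. Add that point to the domain and to $c(\delta)$, with value $g(\delta)$. Between any two added points lies a point of $d'$, so no new limit points arise.

Each individual decision is made by a dense set in $M$. The resulting sequence at $\gamma$ is fair. Taking limits gives a good extension of $p$.

Now let $\beta$ be a limit. If $\operatorname{dom}p$ is bounded in $M\cap\beta$, apply the induction hypothesis. Otherwise take an increasing sequence $\langle\beta_\xi\rangle$ of length $<\kappa$, cofinal in $M\cap\beta$. Construct successively stronger good $r_\xi\in P^M_{\beta_\xi}$ extending $p\restriction\beta_\xi$. At stage $\xi$ take the limit of the earlier conditions, append the remaining part of $p\restriction\beta_\xi$, and use the induction hypothesis. The limit of all the $r_\xi$ is as required.

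Any condition and any fewer than $\kappa$ dense open sets lie in some $M$. So $(\dagger)_\beta$ shows that $P_\beta$ adds no sequences of ordinals of length $<\kappa$.

**STEP 6: All problems are solved.** In (A) we may put any prescribed points in $d'$, after choosing $M$ to contain them. Together with (B), this shows that the generic function at $\gamma$ is total and that each generic $c(\delta)$ is a club of $\delta$. So the function solves $B_\gamma$.

A problem with its clubs is coded by a subset of $\omega_n$. There are $\omega_{n+1}$ nice names for such subsets, and each is a $P_\gamma$-name for some $\gamma<\omega_{n+1}$. List them so that each appears cofinally often. At each stage use the listed name if it denotes a problem with witnessing clubs, and a trivial problem otherwise. ♡

## 3. Predictable Sets

**Context 3.1.** Let $V_{n+1}=L$. For $k=n,\dots,1$, let $V_k$ be the extension of $V_{k+1}$ given by 2.2 for $\omega_k$. The hypotheses of 2.2 hold because the earlier steps add no subsets of $\omega_{k-1}$. Let $V_0$ be obtained from $V_1$ by adding $\omega_{n+1}$ Cohen reals. **We work in $V_0$ unless stated otherwise.**

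All these models have the same cofinalities. For $1\le k\le n$:

(1) $V_k$ satisfies $\mathrm U_k$, and $\omega_m^{<\omega_k}=\omega_m$ for $k\le m\le n$.

(2) Each $V_i$ with $i<k$ is an $\omega_k$-c.c. extension of $V_k$. So if a condition forces that a set is a club in a point of level $\ge k$, it forces that the set includes a fixed club of $V_k$.

In $L$ we have, for each $j<n$, a $\square_{\omega_j}$-sequence $\langle C_\beta:\beta<\omega_{j+1}\text{ limit}\rangle$ [Je]. That is, $C_\beta$ is a club of $\beta$ of order type $\le\omega_j$, and $C_\xi=C_\beta\cap\xi$ at its limit points $\xi$. Let $c_\beta$ be the increasing enumeration of $C_\beta$.

**Fact 3.2.** *In $L$ there are increasing continuous sequences $\ell^j_\alpha$, for $1\le j\le n$ and $\alpha\in S_{\le j}$, of lengths $\pi_j(\alpha)\le\omega_j$, such that:*

*(a) $\ell^j_\alpha$ is cofinal in $\alpha$ if $\alpha$ is a limit, and empty otherwise;*

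*(b) if $\alpha$ has positive level, then almost every $x<\alpha$ is a term $\ell^j_\alpha(\xi)$ and satisfies $\ell^j_x=\ell^j_\alpha\restriction\xi$;*

*(c) for $j<n$, $\ell^j_\alpha$ is a subsequence of $\ell^{j+1}_\alpha$.*

**Proof.** For limit $\alpha$ let $\ell^n_\alpha$ be the identity on $\alpha$. Then let $\ell^j_\alpha=\ell^{j+1}_\alpha\circ c_{\pi_{j+1}(\alpha)}$, using $\square_{\omega_j}$. Clause (b) is inherited by coherence. ♡

Thus, for $\delta\in S_j$, the function $\pi_j$ maps a club of $\delta$ isomorphically onto a club of $\omega_j$.

**Definition 3.3.** Let $h$ be a function on $S_k$, where $k\ge1$.

(1) $h$ is *predictable* if there is a function $g$, a *predictor*, such that for every $x\in S_k$ we have $g(\alpha)=h(x)$ for almost all $\alpha<x$. A subset of $S_k$ is predictable if its characteristic function is.

(2) Let $\delta$ have level $>k$. Then $h$ is *recurrent at* $\delta$ if every stationary subset of $S_k\cap\delta$ has a stationary subset on which $h$ is constant.

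A function of finitely many predictable functions is predictable, and likewise for recurrence.

Fix a club $e\in L$ of $\delta$ of order type $\operatorname{cf}\delta$. By Fodor's lemma, $h$ is recurrent at $\delta$ iff the points of $e\cap S_k$ at which $h$ takes a value for the first time form a null set. So for $h\in V_k$ recurrence means the same in $V_k$ and in $V_0$.

A predictable function is recurrent at every such $\delta$. Indeed, for almost all $x\in S_k\cap\delta$ we have $h(x)=g(\alpha)$ for some $\alpha\in e\cap x$, and Fodor's lemma applies.

**Lemma 3.4.** *Let $A\subseteq S_k$ be predictable, and let $O$ contain almost all $\alpha<x$ for each $x\in A$. Then there is a $k$-semi-club $T$ with $T\cap S_k=A$ and $T\setminus S_k\subseteq O$.*

**Proof.** Let $g$ be a two-valued predictor for $A$. Let $O'$ be the set of $\alpha\in S_{<k}$ with the following two properties: if $g(\alpha)=1$ then $\alpha\in O$; and if $\alpha$ has positive level then $g$ equals $g(\alpha)$ almost everywhere below $\alpha$.

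The set $O'$ includes a club of every $x\in S_k$. Take a condition in the generic filter over $V_k$ that forces this. The points that it forces into $O'$ form a set $O''\in V_k$ with the same property, by 3.1(2).

Apply $\mathrm U_k$ in $V_k$ to the problem which is $\{1\}$ on $S_k$, is $\{0,1\}$ on $O''$, and is $\{0\}$ elsewhere. If $g'$ is a solution, take $T=A\cup\{\alpha\in S_{<k}:g(\alpha)=g'(\alpha)=1\}$. ♡

The next theorem uses $\mathrm U_i$ for all $i\ge k$ to obtain predictions at the single level $k$.

**Theorem 3.5.** *Let $h\in V_k$ be a function on $S_k$ that is recurrent at every point of level $>k$. Then $h$ is predictable.*

**Proof.** Work in $V_k$. We may assume that $h$ maps into $\omega_i$ for some $i$ with $k\le i\le n$, and we use induction on $i$. For $i=k$ apply $\mathrm U_k$, with $B(x)=\{h(x)\}$ on $S_k$ and $B(\alpha)=\omega_k$ elsewhere.

Let $i>k$. It suffices to find a predictable $u:S_k\to\omega_i$ with $u>h$. For then, fixing injections $f_\beta:\beta\to\omega_{i-1}$ for $\beta<\omega_i$, the function $h'(x)=f_{u(x)}(h(x))$ is recurrent everywhere. It is predictable by induction, and $h$ is a function of $u$ and $h'$.

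Let $N=\{x\in S_k:h(x)\ge\pi_i(x)\}$. By recurrence, $N$ is null at every point of $S_i$. We bound $h$ separately on $N$ and off $N$.

View $V_k$ as an $\omega_i$-c.c. extension of $V_i$. Let $p$ in the generic filter force that $N$ is null at every point of $S_i$. In $V_i$ define, for $\alpha\in S_{<i}$,
$$b(\alpha)=\sup\{\beta+1:\text{some extension of $p$ forces that }\alpha\in N\text{ and }h(\alpha)=\beta\}.$$
By the chain condition $b(\alpha)<\omega_i$, and $b$ vanishes almost everywhere below each point of $S_i$. So $B(\alpha)=[b(\alpha),\omega_i)$ on $S_{<i}$, with $B=\{0\}$ on $S_i$, is an $i$-problem of $V_i$. The restriction $u_1$ of a solution to $S_k$ is predictable by continuity, and $u_1>h$ on $N$.

If $x\in S_k\setminus N$, then by 3.2(b) we have $\pi_i(\alpha)>h(x)$ for almost all $\alpha<x$. Choose a limit ordinal $\xi(x)<\omega_k$ such that
$$u_2(x):=\pi_i\big(\ell^k_x(\xi(x))\big)>h(x).$$
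On $N$ define $u_2$ by the same expression, with $\xi(x)=\omega$. By the case $i=k$, the function $\xi$ has a predictor $g$. By 3.2(b) the function $\alpha\mapsto\pi_i(\ell^k_\alpha(g(\alpha)))$, extended arbitrarily where undefined, predicts $u_2$. Take $u=\max(u_1,u_2)$. ♡

**Notation 3.6.** Fix $k\ge1$ and write $V_0=V_k[G]$, where $G$ is generic for a complete $\omega_k$-c.c. Boolean algebra $\mathbb B$ of $V_k$. Given $X\subseteq\Omega$, fix a name for it, and let $b_\alpha$ be the Boolean value of "$\alpha\in X$". For $j\ge k$ and $x\in S_{\le j}$, let $\mathbb B^j_x$ be the complete subalgebra generated by the $b_\alpha$ with $\alpha$ a term of $\ell^j_x$.

By the chain condition every join in $\mathbb B$ is the join of fewer than $\omega_k$ of its terms. So each element of a generated subalgebra is generated by fewer than $\omega_k$ of the generators. Also, by 3.1(1), $\omega_m$ generators produce at most $\omega_m$ elements when $k\le m\le n$.

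**Lemma 3.7.** *Let $a\in V_k$ satisfy $a(x)\in\mathbb B^j_x$ for all $x\in S_k$. Then $a$ is recurrent at every $\delta\in S_i$ with $i\ge j$ and $i>k$.*

**Proof.** By 3.2(c), $a(x)\in\mathbb B^i_x$. For almost all $x\in S_k\cap\delta$, the sequence $\ell^i_x$ is an initial segment of $\ell^i_\delta$ whose length has cofinality $\omega_k$. So $a(x)$ is generated from a shorter initial segment. On a stationary subset of any given stationary set this shorter segment is fixed. That leaves at most $\omega_{i-1}$ possible values of $a$, and one of them is taken stationarily often. ♡

**Conclusion 3.8.** *For every $X\subseteq\Omega$ and $k\ge1$, the set $\{x\in S_k:X\text{ is stationary at }x\}$ is predictable. Hence so is $[\varphi]_k(\bar X)$ for every basic $\varphi$.*

**Proof.** Let $a(x)=\bigwedge_C\bigvee_{\alpha\in C}b_\alpha$, where $C$ ranges over the clubs of $x$ in $V_k$ that consist of terms of $\ell^k_x$. By 3.1(2), the set in question is $\{x\in S_k:a(x)\in G\}$. Since $a(x)\in\mathbb B^k_x$, the function $a$ is predictable by 3.7 and 3.5. ♡

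## 4. Regular Sets and Hulls

We now describe arbitrary subsets of $S_k$ by comparing them with those in $V_k$. A *$k$-test* is a subset of $S_k$ that belongs to $V_k$. Every subset of $S_0$ is a $0$-test.

**Definition 4.1.** Let $\delta$ have positive level. In this definition "null" and "stationary" refer to $\delta$.

(1) $U$ is *regular at* $\delta$ if, for every $k$ and every stationary $E\subseteq S_k$, there is a $k$-test $F$ such that $E\cap F$ is stationary and one of $F\cap U$, $F\setminus U$ is null. This is the interpretation of $\mathrm{Reg}$.

(2) $\mathcal R_j$ is the family of subsets of $\Omega$ that are regular at all points of level $\ge j$.

(3) $U$ is *dense in $H$ at* $\delta$ if $U\setminus H$ is null and every test that has null intersection with $U$ has null intersection with $H$.

(4) A *hull* of $U$ at $\delta$ is a least regular superset of $U$, modulo null sets.

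The sets regular at $\delta$ form a Boolean algebra that contains the levels and is closed under $=_\delta$. So $\mathcal R_1\subseteq\mathcal R_2\subseteq\cdots$ are Boolean algebras. Hulls at points of $S_j$ are definable in $\mathcal L_j$.

**Fact 4.2.** *If $U$ is dense in $H$ at $\delta$, then $U$ and $H$ have the same regular supersets modulo null sets. If $H$ is also regular at $\delta$, it is a hull of $U$.*

**Proof.** Let $R$ be regular, with $U\setminus R$ null. Suppose that $E=(H\setminus R)\cap S_k$ is stationary. Then some $k$-test $F$ meets $E$ in a stationary set and $R$ in a null set. So $F\cap U$ is null while $F\cap H$ is not, contradicting density. ♡

**Lemma 4.3.** *For every $U\subseteq\Omega$ and $1\le j\le n$ there is $H\in\mathcal R_j$ such that $U\subseteq H$, the two sets agree on $S_0$, and $U$ is dense in $H$ at every point of positive level $\le j$.*

**Proof.** Let $H$ agree with $U$ on $S_0$ and contain all points of level $\ge j$. For $1\le k<j$ use 3.6 with $X=U$. Let $a^j(x)$ be the least element of $\mathbb B^j_x$ above $b_x$, and put
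$$H\cap S_k=\{x\in S_k:a^j(x)\in G\}.$$
The fibres of $a^j$ are $k$-tests, so $H\in\mathcal R_j$ by 3.7.

Let $y$ have level in $(k,j]$, and let $F$ be a $k$-test with $F\cap U$ null at $y$. Take a club $C\in V_k$ of $y$ which misses $F\cap U$ and on which 3.2(b) holds. The element $p=\bigwedge_{x\in F\cap C}\neg b_x$ belongs to $G$ and to $\mathbb B^j_y$. It needs fewer than $\omega_k$ generators, so it belongs to $\mathbb B^j_x$ for all large $x\in C$. For large $x\in F\cap C$ we therefore have $a^j(x)\le\neg p$, and so $x\notin H$. ♡

**Conclusion 4.4.** *Let $k\ge1$. A subset of $S_k$ is predictable iff it is regular at every point of positive level. In particular, all semi-clubs belong to $\mathcal R_1$.*

**Proof.** A predictable set has the form considered in 3.8. The proof there exhibits it as a union of fibres of an everywhere recurrent function of $V_k$. So it is regular at all points of level $>k$. At the other points it is null.

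Conversely, let $U\subseteq S_k$ be regular everywhere. By 4.2, for every $j>k$ and $\delta\in S_j$ we have $U=_\delta\{x\in S_k:a^j(x)\in G\}$. Let $p\in G$ force this statement. By 3.1(2), $p\wedge b_x=p\wedge a^j(x)$ for almost all $x\in S_k$ below each such $\delta$. So $x\mapsto p\wedge b_x$ is recurrent everywhere by 3.7, and predictable by 3.5. Finally, $U=\{x\in S_k:p\wedge b_x\in G\}$. ♡

We need two ways of splitting sets simultaneously at all points of one level.

**Lemma 4.5.** *Let $k<j$ and $E\subseteq S_k$. There is $N\subseteq S_k$ in $\mathcal R_j$ such that, whenever $E$ is stationary at $\delta\in S_j$, both $E\cap N$ and $E\setminus N$ are stationary at $\delta$, and $N$ is null at almost all $y<\delta$ of positive level.*

**Proof.** Using the $\square_{\omega_{j-1}}$-sequence, list in $L$ as $\langle N_\nu:\nu<\omega_j\rangle$ the sets
$$\{\xi<\omega_j\text{ limit}:\operatorname{otp}C_\xi=\zeta,\ c_\xi(\eta)=\beta\}\qquad(\eta<\zeta\le\omega_{j-1},\ \beta<\omega_j).$$
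By coherence, no $N_\nu$ reflects below $\omega_j$.

Every stationary subset of $\omega_j$ is split by some $N_\nu$ into two stationary parts. To see this, shrink it so that $\operatorname{otp}C_\xi=\zeta$ is constant. For some $\eta<\zeta$ the regressive function $\xi\mapsto c_\xi(\eta)$ is not almost constant on it, since otherwise almost all these $C_\xi$ would coincide. Now apply Fodor's lemma.

Let $A_\nu$ be the set of $\delta\in S_j$ at which $E$ is null or is split by $\pi_j^{-1}[N_\nu]$ into two stationary parts. These sets cover $S_j$. By 3.8 they have two-valued predictors $g_\nu$. Then $g(\alpha)=\min\{\nu:g_\nu(\alpha)=1\}$, taken as $0$ if there is no such $\nu$, predicts $h(\delta)=\min\{\nu:\delta\in A_\nu\}$.

By 3.4 take a $j$-semi-club that includes $S_j$ and whose other points have level $0$ or are points of continuity of $g$. Redefine $g$ to be $0$ outside it and $h$ on $S_j$. Now $g$ is continuous. Put
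$$N=\{x\in S_k:\pi_j(x)\in N_{g(x)}\}.$$
At $\delta\in S_j$ this set agrees almost everywhere with $S_k\cap\pi_j^{-1}[N_{h(\delta)}]$. So only its regularity remains to be checked, and we may assume $k\ge1$.

Let $E'\subseteq S_k$ be stationary at a point of level $\ge j$. Then $g$ has a constant value $\nu$ on a stationary subset $E''$. The set $S_k\cap g^{-1}(\nu)$ is predictable, hence regular. So it almost includes a $k$-test $F$ meeting $E''$ in a stationary set. One of $F\cap\pi_j^{-1}[N_\nu]$ and $F\setminus\pi_j^{-1}[N_\nu]$ is the required test. ♡

**Lemma 4.6.** *For every finite tuple $X$ and $1\le j\le n$ there is $K\in\mathcal R_{j+1}$ with the following property. Let $U$ be a fibre of $X$ and $F$ a $k$-test with $k\ge1$. If $U\cap F$ is stationary at $\delta\in S_j$, then $K$ splits it into two parts stationary at $\delta$.*

**Proof.** The tuple $X$ lies in an extension $V'$ of $V_1$ by boundedly many of the Cohen reals. Let $c:\omega_j\to2$ be Cohen generic over $V'$, taken from later coordinates. Put $K=\{x\in S_{<j}:c(\pi_j(x))=1\}$. As $\pi_j\in L$ takes only $\omega_j$ values, $K\in\mathcal R_{j+1}$.

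If $C\in V'$ is a club of $\delta$, then $\pi_j[U\cap F\cap C]$ is an infinite set in $V'$. So $c$ takes both values on it. Every club of $\delta$ includes one from $V'$. ♡

## 5. Elimination of Quantifiers (Reduced Case)

Let $X$ be a tuple, viewed as a function into a finite set $A$. Its *$j$-hull* is the tuple $X^*=\langle H_a:a\in A\rangle$, where $H_a$ is given by 4.3 for the fibre $X^{-1}(a)$. We also view it as the function $X^*(x)=\{a:x\in H_a\}$.

**Theorem 5.1.** *For $1\le j\le n$ and every $\mathcal L_j$-formula $\varphi$:*

*(1) $[\varphi]_j(\bar X)$ is predictable for all $\bar X$.*

*(2) If $\varphi=\varphi(\bar X,\bar Z)$, then for all $\bar X$ there is $\bar Z$ in the Boolean algebra generated by $\bar X$ and $\mathcal R_{j+1}$ such that $\varphi(\bar X,\bar Z)$ holds at every $\delta\in S_j$ at which $\exists\bar Z\varphi$ holds.*

*(3) One can compute a basic $\varphi^*$ such that $\delta\models\varphi(X)\leftrightarrow\varphi^*(X^*)$ for all $X$ and all $\delta\in S_j$.*

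*(4) If $\varphi$ is a sentence, it has the same truth value at all points of $S_j$, and this value is computable.*

The proof is by induction on $j$ and occupies this section and the next. Fix $j$, and assume the theorem for all smaller positive levels. In this section the quantifiers of $\mathcal L_j$ are restricted to regular sets.

**Definition 5.2.** Let $\psi(\bar X,\bar Z)$ and $\theta(\bar X)$ be basic $\mathcal L_j$-formulas. We say that $\theta$ *eliminates $\bar Z$ from* $\psi$ if:

(a) whenever $\bar X,\bar Z$ are regular at $\delta\in S_j$ and $\delta\models\psi(\bar X,\bar Z)$, we have $\delta\models\theta(\bar X)$;

(b) for every $\bar X$ in $\mathcal R_j$ there is $\bar Z$ in $\mathcal R_j$ such that $\delta\models\theta(\bar X)\to\psi(\bar X,\bar Z)$ for all $\delta\in S_j$.

**Proposition 5.3.** *From a basic $\psi(\bar X,\bar Z)$ one can compute a basic formula that eliminates $\bar Z$ from it.*

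**Proof.** Eliminations can be carried out successively. They also respect disjunctions. Indeed, suppose $\theta_1,\theta_2$ eliminate $\bar Z$ from $\psi_1,\psi_2$. By 3.8 and 3.4 there is a $j$-semi-club $T$ with $T\cap S_j=[\theta_1]_j(\bar X)$. Use the first witness on $T$ and the second off $T$. The result is in $\mathcal R_j$ by 4.4.

A variable $Z$ has *sort* $k$ if it occurs only in the context $Z\cap S_k$. Splitting sets into levels, we may assume that each variable to be eliminated has a sort $<j$. We show by downward induction on $k\le j$ that any tuple of variables with sorts in $[k,j)$ can be eliminated. The case $k=j$ is empty. Let $k<j$, and let $Z$ be the tuple of those variables that have sort $k$.

**STEP 1: A normal form.** Subsets of $S_k$ are null at points of level $\le k$. So inside a subterm $[\chi]_i(\dots)$ with $i\le k$ we may replace $Z$ by empty sets.

Any other subterm $[\chi]_i(\bar t)$ containing $Z$ has $k<i<j$. Working from the inside out, replace it by $Y\cap S_i$, where $Y$ is a new variable, and add the conjunct $Y\cap S_i=[\chi]_i(\bar t)$. The value so prescribed is regular, by 5.1(1) for $i$ and 4.4. So we may add the new variables to those to be eliminated. All of them have sort $>k$. By the downward induction, it now suffices to eliminate $Z$ in such a way that the other variables keep their sorts.

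Regard the maximal subterms not containing $Z$ as a tuple $X$ of parameters. They are regular at $\delta$, or in $\mathcal R_j$, whenever the variables are. Split into disjuncts according to which Boolean cells are null. Each disjunct consists of a basic formula $\psi_0(X)$ and the following clauses, for some finite relation $\Gamma$:

$(\alpha)$ $(X(x),Z(x))\in\Gamma$ for almost all $x\in S_k$;

$(\beta)$ each pair in $\Gamma$ is taken on a stationary subset of $S_k$;

$(\gamma_i)$ for $k<i<j$: $\ \tau_i(y;X,Z)=Y_i(y)$ for almost all $y\in S_i$.

Here $\tau_i(y;X,Z)$ is the tuple of truth values at $y$ of a finite list of $\mathcal L_i$-formulas. The tuple $Y_i$ consists of subsets of $S_i$ that occur among the parameters.

**STEP 2: The eliminating formula.** For a tuple $v$ of truth values, let $\chi_{i,v}(X,Z)$ be the $\mathcal L_i$-formula saying that $\tau_i=v$, that $(\alpha)$ holds, and that $(\gamma_{i'})$ holds for $k<i'<i$. Let $\theta$ be the conjunction of $\psi_0$ and:

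$(\alpha')$ $X(x)\in\operatorname{dom}\Gamma$ for almost all $x\in S_k$;

$(\beta')$ each member of $\operatorname{dom}\Gamma$ is taken by $X$ on a stationary subset of $S_k$;

$(\gamma'_i)$ for $k<i<j$: $\ y\models\exists Z\,\chi_{i,Y_i(y)}(X,Z)$ for almost all $y\in S_i$.

The formula $\theta$ is basic, since its quantifiers occur only inside the symbols $[\exists Z\chi_{i,v}]_i$. Clause 5.2(a) follows from $(*)$ of 1.1.

To prove 5.2(b), fix $X$ in $\mathcal R_j$ and let $D=[\theta]_j(X)$. By 3.8 and 3.4 there is a $j$-semi-club $T$ with $T\cap S_j=D$ which contains no point at which the pointwise requirement in $(\alpha')$ or in some $(\gamma'_i)$ fails.

**STEP 3: Witnesses for one level.** Let $k<i<j$ and let $Y$ be a member of $Y_i$. We claim that $Y\cap T$ is regular at every $y$ of positive level.

If the level of $y$ is at most $i$, the set is null at $y$. If it is at least $j$, use $Y,T\in\mathcal R_j$. Suppose it lies strictly between. If $y\notin T$, then $T$ is null at $y$. If $y\in T$, then some $Z$ satisfies $(\gamma_i)$ at $y$. So $Y$ agrees almost everywhere below $y$ with a set $[\chi]_i(X,Z)$, which is regular by 5.1(1) for $i$ and 4.4.

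By 4.4 each such $Y\cap T$ is therefore predictable. Extending these sets to $i$-semi-clubs, we get a tuple $g_i$ in $\mathcal R_1$ which has the value $Y_i(y)$ almost everywhere below each $y\in T\cap S_i$.

By 5.1(2) for $i$ choose witnesses $Z_{i,v}$ for $\chi_{i,v}$. They are in $\mathcal R_j$, because $\mathcal R_{i+1}\subseteq\mathcal R_j$. Put $Z_i(x)=Z_{i,g_i(x)}(x)$. Then $Z_i$ is in $\mathcal R_j$, and
$$y\models\chi_{i,Y_i(y)}(X,Z_i)\qquad\text{for all }y\in T\cap S_i.$$

**STEP 4: Gluing the levels.** Call a point $y$ *correct* for a tuple $Z$ in the following cases: its level is below $k$; or $y\in S_k$ and $(X(y),Z(y))\in\Gamma$; or $y\in S_i$ with $k<i<j$ and $\tau_i(y;X,Z)=Y_i(y)$.

By Step 3, each $y\in T\cap S_i$ is correct for $Z_i$, and so are almost all points below it. The set $T\cap S_i$ is predictable. So 3.4 gives an $i$-semi-club $T_i$ with $T_i\cap S_i=T\cap S_i$, all of whose points are correct for $Z_i$.

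Let $T_k=S_k$. Let $Z_k(x)$ be the first $z$ with $(X(x),z)\in\Gamma$, or a fixed value if there is none. For $x\in S_k$ define
$$Z(x)=Z_i(x),\quad\text{where $i<j$ is largest with }x\in T_i .$$
This tuple is in $\mathcal R_j$. Every point of $T\cap S_k$ is correct for it.

Let $y\in T$ have level strictly between $k$ and $j$, and let $i$ be largest with $y\in T_i$. Then $i$ is at least the level of $y$. Almost all points below $y$ lie in $T_i$ and in no later $T_{i'}$. So $Z$ and $Z_i$ agree at almost all points of $S_k$ below $y$, and $y$ is correct for $Z$. Hence $(\alpha)$ and all $(\gamma_i)$ hold at every $\delta\in D$.

**STEP 5: Stationarity.** For each $a\in\operatorname{dom}\Gamma$, apply 4.5 repeatedly to $X^{-1}(a)\cap S_k$ and to what remains of it. We obtain disjoint sets $N_{a,z}\subseteq X^{-1}(a)\cap S_k$ in $\mathcal R_j$, one for each $(a,z)\in\Gamma$. For every $\delta\in D$ they are stationary at $\delta$ and null at almost all $y<\delta$ of positive level.

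Redefine $Z$ to be $z$ on $N_{a,z}$. This achieves $(\beta)$, and it preserves $(\alpha)$ and the $(\gamma_i)$. ♡

## 6. Generality

We now allow arbitrary sets and complete the induction.

**Proof of 5.1 for $j$.** We prove (3) by induction on $\varphi$, and obtain (2) along the way. We may assume that every atomic subformula has one of the three forms treated below. Let $X$ take values in $A$, and write $X_1$ for one of its components.

*Boolean equations in the variables and the constants $S_k$.* Such an equation says that certain sets $X^{-1}(a)\cap S_k$ are null. By density, this holds iff the corresponding sets $H_a\cap S_k$ are null.

*The formula $\mathrm{Reg}(X_1)$.* This holds iff, for almost all $x$, all members of $X^*(x)$ agree in the coordinate of $X_1$. Indeed, if $X_1$ is regular, the hull of each fibre is almost included in $X_1$ or in its complement, as the fibre is. Conversely, if the members agree, then $X_1$ is almost equal to the union $t(X^*)$ of those $H_a$ for which $a$ has $1$ in that coordinate.

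*The formula $X_1=[\chi]_i(X)$, where $i<j$.* The right side is regular. So the formula is equivalent to the conjunction of $\mathrm{Reg}(X_1)$ and $t(X^*)=[\chi]_i(X)$.

By 5.1(3) for $i$, the truth of $\chi(X)$ at $y\in S_i$ is given by a computable formula in the hulls at $y$ of the fibres $X^{-1}(a)$. By 4.3 and 4.2 these are also the hulls at $y$ of the sets $H_a$. Since hulls are definable in $\mathcal L_i$, we can compute an $\mathcal L_i$-formula $\chi'$ with $[\chi]_i(X)=[\chi']_i(X^*)$. This gives a basic formula in $X^*$.

Connectives are immediate. Consider $\exists Z\varphi(X,Z)$, where $Z$ is a single set. For tuples $R$ and $R'$ with values in $\mathcal P(A)$ and $\mathcal P(A\times2)$ respectively, let $\psi(R,R')$ be the basic formula saying:

(i) $R'(x)$ projects onto $R(x)$ for almost all $x$;

(ii) $R'(x)$ is a singleton for almost all $x\in S_0$;

(iii) $\varphi^*(R')$.

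Let $\theta(R)$ eliminate $R'$ from $\psi$, by 5.3. We show that $\theta$ serves as $(\exists Z\varphi)^*$.

If $\delta\models\varphi(X,Z)$, then $\delta\models\psi(X^*,(X,Z)^*)$, because the hull of a union of two sets is the union of their hulls. So $\delta\models\theta(X^*)$.

For the converse, let $D=[\theta]_j(X^*)$. Take $R'$ in $\mathcal R_j$ such that $\psi(X^*,R')$ holds at all points of $D$. Take $K$ for $X$ from 4.6. If exactly one $z$ satisfies $(X(x),z)\in R'(x)$, let $Z(x)=z$. Otherwise let $Z(x)=K(x)$. Then $Z$ belongs to the algebra generated by $X$ and $\mathcal R_{j+1}$.

Fix $\delta\in D$. We claim that $(X,Z)^*=_\delta R'$. Given $(a,z)$, let $U$ be the corresponding fibre of $(X,Z)$, and let $Q=\{x:(a,z)\in R'(x)\}$. The set $Q$ is regular at $\delta$, and it almost includes $U$ by (i). By 4.2 it suffices to show that $U$ is dense in $Q$.

On $S_0$ the two sets are almost equal, by (ii). Let $F$ be a $k$-test with $k\ge1$ and $F\cap Q$ stationary. Since $Q$ is regular, we may shrink $F$ to a stationary $k$-test almost included in $Q$. By (i) it is almost included in $H_a$. So $F\cap X^{-1}(a)$ is stationary, by density. By 4.6, $K$ takes the value $z$ on a stationary part of this set. Almost all points of that part are in $U$. This proves the claim.

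By (iii) and the induction hypothesis, $\varphi(X,Z)$ holds at every $\delta\in D$. This proves (3). It also proves (2) for a single variable, and (2) for tuples follows by iteration. Clause (1) follows from (3) and 3.8.

For (4), clause (3) turns a sentence into a basic sentence. By induction on terms, every closed term denotes a computable union of levels. The only nontrivial case is $[\chi]_i(\bar t)$. There $\chi(\bar t)$ amounts to an $\mathcal L_i$-sentence, so by (4) for $i$ the value is $S_i$ or $\emptyset$, and we can compute which. A union of levels is null at $\delta\in S_j$ iff it includes no $S_k$ with $k<j$. ♡

Combining 5.1(4) with 1.7, we obtain:

**Theorem 6.1 (Decidability Theorem).** *For every $n\ge1$ there is a cofinality preserving forcing extension of $L$ in which, for all $j\le n$:*

*(1) the monadic theory of $\omega_j$ is decidable;*

*(2) the monadic theory of the class of ordinals below $\omega_{j+1}$ is decidable.*

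*The algorithms are uniform in $j$ and do not depend on $n$.* ♡

**Conclusion 6.2.** *If ZFC is consistent, then for each $n\ge2$ the statement "the monadic theory of $\omega_n$ is decidable" is neither provable nor refutable in ZFC.*

**Proof.** It is not refutable, by 6.1. By [LiSh1], it is consistent relative to ZFC that the monadic theory of $\omega_2$ is undecidable. Now $\omega_{i+1}$ is the least limit ordinal with no cofinal subset of order type $\le\omega_i$. So $\omega_2$ is monadically definable in every larger ordinal, and its theory reduces to that of $\omega_n$. ♡

**Remark.** The iteration in 3.1 starts at the largest cofinality and proceeds downwards. This is why it gives a separate model for each $n$. We do not know whether one model can serve for all $n$.
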